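\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\ord}{ord}
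\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Homogeneous ideals for fusion products]{Homogeneous ideals for fusion products:\\ the classical types and $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fusion product of two arbitrary simple finite-dimensional modules is shown to have the presentation conjectured by E.~Feigin and Fourier, for every simple Lie algebra of classical type and for $G_2$. In these types we deduce the conjecture of Chari, Fourier and Sagaki for two tensor factors, in graded form, and defining relations for all PBW graded simple modules. The types $E_6,E_7,E_8$ and $F_4$ are not settled.
\end{abstract}
\maketitle

\section{Introduction}
Let $\lie g$ be a simple complex Lie algebra with current algebra $\lie g[t]=\lie g\otimes\C[t]$, and let $(\lambda,\mu)$ be a pair of dominant integral weights. Following Fourier \cite{Fou}, who works with $\lie{sl}_n$, we denote by $F_{\lambda,\mu}$ the largest graded integrable module of highest weight $\lambda+\mu$ which is killed by $\lie g\otimes t^2\C[t]$ and whose generator $\one$ satisfies
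\[
(f_\alpha\otimes t)^{\min\{\lambda(h_\alpha),\mu(h_\alpha)\}+1}.\one=0\quad\text{for all positive roots }\alpha .
\]
As a $\lie g$-module,
\[
F_{\lambda,\mu}\cong\bigoplus_{\tau\in P^+}V(\tau)^{\oplus a_{\lambda,\mu}^\tau}.
\]
The module $F_{\lambda,\mu}$ maps onto the fusion product $V(\lambda)_{c_1}\ast V(\mu)_{c_2}$ of \cite{FL}. Hence $a_{\lambda,\mu}^\tau$ is at least the multiplicity $c_{\lambda,\mu}^\tau$ of $V(\tau)$ in $V(\lambda)\otimes V(\mu)$. This map is conjectured to be an isomorphism. The conjecture is stated in \cite{Fou} and goes back to E.~Feigin, see \cite{FlFL}. Our result is the following.

\begin{thm*}
Suppose $\lie g$ is of type $A_n$, $B_n$, $C_n$, $D_n$ or $G_2$. Then for all dominant weights $\lambda,\mu$ and all $c_1\ne c_2$,
\[
F_{\lambda,\mu}\cong V(\lambda)_{c_1}\ast V(\mu)_{c_2}.
\]
In particular $a_{\lambda,\mu}^\tau=c_{\lambda,\mu}^\tau$ for all dominant weights $\tau$.
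\end{thm*}

\noindent
The main theorem of \cite{Fou} gives this for $\lie{sl}_n$ in three situations: two rectangular weights, the Pieri cases $\mu\in\{\omega_j,k\omega_1\}$, and $\lambda\gg\mu$. Further families come from Demazure modules \cite{CV} and Kirillov--Reshetikhin modules \cite{Nao}. Barth and Kus \cite{BK} proved the conjecture in types $A_2$ and $C_2$, and in type $G_2$ under a condition on the weights.

The closest work is the recent preprint \cite{DFA}. It introduces the \emph{dual fusion algebra} $\cA=\bigoplus_{\lambda,\mu}(V(\lambda)\ast V(\mu))^*$ and shows that it is a domain. It also studies whether $\cA$ is finitely generated, normal and Gorenstein, together with the above presentation and Schur positivity. We have seen only excerpts of its introduction and cannot state the range of its theorems. We claim no priority for any case treated there, in particular not for type $A$, and we use none of its results.

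We do not decide the conjecture in types $E_6,E_7,E_8,F_4$. All steps of the proof except the last are valid in every type, see Remark~\ref{rem-exc}.\\

\noindent
The theorem has three consequences.

The first concerns tensor products. Chari, Fourier and Sagaki \cite{CFS} ordered the pairs of dominant weights with a fixed sum, and conjectured that all multiplicities $c_{\lambda,\mu}^\tau$ grow along this order. In type $A$ this is the Schur positivity conjecture of Lam, Postnikov and Pylyavskyy, proved by Speyer \cite{Spe}; see \cite{GJ} for a recent account. We obtain it in all classical types and for $G_2$, degree by degree (Corollary~\ref{cor-cfs}).

The second concerns local Weyl modules for $\lie g\otimes\C[t]/(t^2)$. We identify them with fusion products whenever the highest weight can be split evenly (Corollary~\ref{cor-weyl}).

The third concerns the PBW filtration of a simple module. Defining relations for the associated graded module were found in types $A$ and $C$ by Feigin, Fourier and Littelmann \cite{FFLa,FFLb}, and \cite{Fou} uses them as an input. We argue in the opposite direction and obtain these relations in types $B$ and $D$ as well (Corollary~\ref{cor-pbw}).\\

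\noindent
Our proof is geometric. The fusion filtration is dual to the filtration of sections on $G/B\times G/B$ by the order of vanishing along the diagonal, familiar from Gaussian maps \cite{Kum,Hag}. We first show that the conjecture holds as soon as the Rees algebra of this filtration is finitely generated and $\cA$ is normal. We then derive both properties from a single section of low weight which vanishes to high order along the diagonal.

The use of such sections is due to Lakshmibai, Mehta and Parameswaran \cite{LMP}, in the form of Frobenius splittings of maximal multiplicity. Such splittings were constructed from minors by Lauritzen and Thomsen \cite{LT} in type $A$ and by Thomsen \cite{Tho} in type $C$, and Hague \cite{Hag} treated $G_2$. Our symplectic section is modelled on these constructions. For the orthogonal groups we know of no earlier construction. There we combine minors with a square root of the invariant bilinear form. The passage from a log Calabi--Yau pair to a Cox ring follows the ideas of \cite{GOST,KO}.

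Section~\ref{prelim} fixes notation, and Section~\ref{graded} contains the definition of $F_{\lambda,\mu}$ and the main theorem. In Section~\ref{diagonal} we translate fusion products into geometry. Section~\ref{normal} shows that normality implies the presentation, and Section~\ref{criterion} gives a criterion for normality, which is verified in Section~\ref{minors}. The three consequences are derived in Section~\ref{poset}.

\section{Preliminaries}\label{prelim}
For the sake of an induction we allow $\lie g=\lie n^+\oplus\lie h\oplus\lie n^-$ to be semisimple, and we put $\lie b=\lie h\oplus\lie n^+$. Let $I$ index the simple roots, let $R^+$ be the set of positive roots and $N=|R^+|$. For $\alpha\in R^+$ we fix an $\lie{sl}_2$-triple $\{e_\alpha,h_\alpha,f_\alpha\}$, and we write $h_i=h_{\alpha_i}$. As usual, $W$ is the Weyl group, $\omega_i$ are the fundamental weights, $\rho=\sum\omega_i$, and $P^+$ is the set of dominant integral weights. The simple module $V(\lambda)$ has highest weight vector $v_\lambda$.

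Let $G$ be the simply connected group of $\lie g$, with Borel subgroup $B=TU$ and opposite unipotent group $U^-$. We put $X=G/B$ and $Z=X\times X$.

\subsection{}
We recall the fusion product \cite{FL}. For $c_1\neq c_2$ let $x\otimes t^k$ act on $V=V(\lambda)\otimes V(\mu)$ by $c_1^k\,x\otimes1+c_2^k\,1\otimes x$. The vector $v=v_\lambda\otimes v_\mu$ is cyclic. The degree in $t$ defines a filtration $V^{\le d}=U(\lie g[t])^{\le d}v$, and $V(\lambda)_{c_1}\ast V(\mu)_{c_2}$ is the associated graded module.

A substitution $t\mapsto at+b$ preserves the filtration and only rescales the action on the graded module. We may therefore take $(c_1,c_2)=(1,0)$, and we write $V(\lambda)\ast V(\mu)$. Then $y\otimes t^k$ acts as $y'=y\otimes 1$ for every $k\geq1$, and by the PBW theorem
\begin{equation}\label{filt}
V^{\le d}=\operatorname{span}\{\,g\,(y')^jv\mid g\in G,\ y\in\lie g,\ j\le d\,\}.
\end{equation}

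\subsection{}
We use the language of pairs \cite{KM}. A pair $(Y,\Theta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_Y+\Theta$ is $\Q$-Cartier. It is \emph{lc} (respectively \emph{klt}) if all prime divisors $\Gamma$ over $Y$ have log discrepancy $\geq0$ (respectively $>0$). It is \emph{plt} if all exceptional $\Gamma$ have log discrepancy $>0$.

Suppose $\Omega$ is a rational $k$-canonical form with $\dv\Omega=-k\Theta$. Then the log discrepancy of $\Gamma$ is $1+\frac1k\ord_\Gamma\Omega$, so it depends on $\Omega$ only and not on the birational model $Y$. We need the following results.

\begin{enumerate}
\item[(S1)] The log canonical threshold of a function at a smooth point does not increase under restriction to a smooth subvariety through this point, nor under specialization in a family \cite[\S9.5]{Laz}. In particular, the threshold of a polynomial at $0$ is at least that of its lowest homogeneous part. This in turn is at least the threshold of the initial monomial of that part, for any monomial order.
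\item[(S2)] If $Y$ is smooth and projective, $(Y,\Theta)$ is klt and $-(K_Y+\Theta)$ is ample, then the Cox ring of $Y$ is finitely generated \cite[Corollary 1.3.2]{BCHM}.
\item[(S3)] If $Y_0$ is a reduced Cartier divisor and $(Y,Y_0)$ is plt, then $Y_0$ is normal, and both $Y$ and $Y_0$ are klt. Varieties which are klt have rational singularities and so are Cohen--Macaulay \cite[5.22, 5.50, 5.51]{KM}.
\end{enumerate}

\section{The graded modules}\label{graded}
\begin{defn}
For $\lambda,\mu\in P^+$ let $F_{\lambda,\mu}$ be the $\lie g[t]$-module generated by $\one$ subject to the relations
\begin{gather}
\lie n^+[t].\one=0,\quad (\lie h\otimes t\C[t]).\one=0,\quad (\lie n^-\otimes t^2\C[t]).\one=0,\label{rel1}\\
h.\one=(\lambda+\mu)(h)\one,\quad f_\alpha^{(\lambda+\mu)(h_\alpha)+1}.\one=0,\label{rel2}\\
(f_\alpha\otimes t)^{\min\{\lambda(h_\alpha),\mu(h_\alpha)\}+1}.\one=0,\label{rel3}
\end{gather}
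for all $h\in\lie h$ and $\alpha\in R^+$.
\end{defn}
This module is graded, integrable over $\lie g$, and killed by the ideal $\lie g\otimes t^2\C[t]$. Thus $\lie g\otimes t$ acts by commuting operators, and $F_{\lambda,\mu}=U(\lie g)S(\lie n^-\otimes t).\one$ is finite-dimensional. Its component of degree $0$ is $V(\lambda+\mu)$. The next lemma is contained in \cite{Fou} for $\lie{sl}_n$.

\begin{lem}\label{surj}
There is a surjection $F_{\lambda,\mu}\twoheadrightarrow V(\lambda)\ast V(\mu)$ of graded modules. It is bijective in degree $0$.
\end{lem}
\begin{proof}
On $V$ the elements $y\otimes t^k$ with $k\ge2$ act like $y\otimes t$, and $\lie h\otimes t$ acts on $v$ by scalars. This gives \eqref{rel1} in the graded module, and \eqref{rel2} is clear. Moreover $(f_\alpha')^{\lambda(h_\alpha)+1}v=0$. The substitution $t\mapsto1-t$ exchanges the roles of $\lambda$ and $\mu$, so \eqref{rel3} follows.
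\end{proof}

We can now state the main theorem in full.
\begin{thm}\label{main}
Let $\lie g$ be simple of type $A_n$, $B_n$, $C_n$, $D_n$ or $G_2$.
\begin{enumerate}
\item The map of Lemma~\ref{surj} is an isomorphism for all $\lambda,\mu\in P^+$.
\item The algebra $\cA=\bigoplus_{\lambda,\mu}(V(\lambda)\ast V(\mu))^*$ is a finitely generated normal Gorenstein domain with rational singularities.
\end{enumerate}
\end{thm}
The product on $\cA$ is described in the next section. The proof of the theorem is completed at the end of Section~\ref{minors}.

\section{Fusion products and the diagonal}\label{diagonal}
In this section and the next two, $\lie g$ is an arbitrary semisimple Lie algebra.

\subsection{}
We consider the normal domain
\[
\cS=\C[G/U\times G/U]=\bigoplus_{\lambda,\mu\in P^+}\cS_{\lambda,\mu},\qquad \cS_{\lambda,\mu}=(V(\lambda)\otimes V(\mu))^*,
\]
where $\varphi(g_1,g_2)=\varphi(g_1v_\lambda\otimes g_2v_\mu)$. The space $\cS_{\lambda,\mu}$ is the space of sections of a line bundle on $Z$. This bundle is the anticanonical one for $\lambda=\mu=2\rho$.

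Let $\ord\varphi$ be the order of vanishing of $\varphi$ along the preimage of the diagonal of $Z$. For $\varphi\in\cS_{\lambda,\mu}$ we have $\ord\varphi\ge d$ if and only if
\[
\varphi(g\exp(sy),g)=\sum_{j\geq0}\frac{s^j}{j!}\,\varphi(g(y')^jv)
\]
is divisible by $s^d$ for all $g\in G$ and $y\in\lie g$. By \eqref{filt} this means that $\varphi$ vanishes on $V^{\le d-1}$. We define
\[
\cR=\bigoplus_{d\in\Z}\{\varphi\in\cS\mid\ord\varphi\geq d\}\,s^{-d}\subset\cS[s^{\pm1}],\qquad \cA=\cR/s\cR .
\]
Then $\cA_{\lambda,\mu}$ is the graded dual of $V(\lambda)\ast V(\mu)$. The ring $\cR$ is normal, being the intersection of $\cS[s^{\pm1}]$ with a valuation ring. We put
\[
\cX=\Spec\cR,\qquad \cX_0=\Spec\cA=\{s=0\},
\]
and we add a superscript $G$ when the group has to be specified.

\subsection{}
Let $B$ act on $\lie g/\lie b$ by $\Ad$, and on $T$ by multiplication through $B\to T$. We put
\[
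\cY=G\times^B(\lie g/\lie b\times T\times T).
\]
This is a principal $T\times T$-bundle over the tangent bundle $G\times^B\lie g/\lie b$ of $X$. A linear form $\psi\in F_{\lambda,\mu}^*$ defines a function on $\cY$ by
\[
p_\psi[g,y,a_1,a_2]=\lambda(a_1)\mu(a_2)\,\psi\big(g\exp(y\otimes t).\one\big).
\]
The vectors $g\exp(y\otimes t).\one$ span $F_{\lambda,\mu}$, so the map $\psi\mapsto p_\psi$ is injective. We denote its image by $\cM_{\lambda,\mu}$. The degree of $\psi$ corresponds to the degree of $p_\psi$ in $y$.

By Lemma~\ref{surj} we have $\cA_{\lambda,\mu}\subset\cM_{\lambda,\mu}$. Here the class of $\varphi s^{-d}$ becomes the function
\[
[g,y,a_1,a_2]\mapsto\lim_{s\to0}s^{-d}\varphi(g\exp(sy)a_1,ga_2).
\]
Thus $\cA$ is a subalgebra of $\C[\cY]$, and in particular a domain. Part (1) of Theorem~\ref{main} says that $\cM_{\lambda,\mu}\subset\cA$.

\subsection{}
For $J\subset I$ let $G_J$ be the derived group of the Levi subgroup with simple roots $J$. It is simply connected. Let $\pi_i(g)$ be the coefficient of $v_{\omega_i}$ in $gv_{\omega_i}$. We put
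\[
\pi_J(g_1,g_2)=\prod_{i\notin J}\pi_i(g_1)\pi_i(g_2),\qquad \pi=\pi_\emptyset\in\cS_{\rho,\rho}.
\]

\begin{lem}\label{levi}
There is an isomorphism of $\C[s]$-algebras $\cR^G[\pi_J^{-1}]\cong\cR^{G_J}\otimes\C[Y_J]$, where $Y_J$ is the product of an affine space and a torus. Moreover, the natural map $\cY\to\cX_0$ is an open immersion whose image contains $\{\pi\neq0\}\cap\cX_0$.
\end{lem}
\begin{proof}
Let $U_J^-$ be the unipotent radical of the opposite parabolic subgroup. Let $T_J'\subset T$ be the subtorus generated by the coroots $h_i$ with $i\notin J$. Multiplication identifies
\[
U_J^-\times G_J/(U\cap G_J)\times T'_J\quad\text{with}\quad\Big\{\prod_{i\notin J}\pi_i\neq0\Big\}\subset G/U .
\]
Identify $U_J^-$ with an affine space. Let $u_1,u_2$ be its coordinate vectors on the two factors, and let $a_1,a_2$ be the coordinates on $T_J'$. Then
\[
\cS^G[\pi_J^{-1}]=\cS^{G_J}[u_1-u_2,\,u_2,\,a_1^{\pm1},\,a_2^{\pm1}].
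\]
The preimage of the diagonal is the product of $\{u_1=u_2\}$, the corresponding preimage for $G_J$, and $T_J'\times T_J'$. Since $\ord\pi_J=0$, we obtain
\begin{equation}\label{chart}
\cR^G[\pi_J^{-1}]=\cR^{G_J}\big[(u_1-u_2)/s,\,u_2,\,a_1^{\pm1},\,a_2^{\pm1}\big].
\end{equation}
This is the first claim.

For $J=\emptyset$ we have $\cR^{G_J}=\C[s]$. Modulo $s$, the vector $(u_1-u_2)/s$ becomes the fibre coordinate of the tangent bundle of the big cell. Hence $\cA[\pi^{-1}]$ is the coordinate ring of $\{\pi\ne0\}\subset\cY$, which is the part of $\cY$ over the big cell. The $G$-translates of this set cover $\cY$, and the second claim follows.
\end{proof}

\subsection{}
The group $H=G\ltimes\lie g$ acts on $F_{\lambda,\mu}$ and on $V(\lambda)\ast V(\mu)$, where $y_0\in\lie g$ acts as $\exp(y_0\otimes t)$. It also acts on $\cY$: the group $G$ acts on the left, and
\[
y_0\cdot[g,y,a_1,a_2]=[g,y+\Ad(g^{-1})y_0,a_1,a_2].
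\]
The map $\psi\mapsto p_\psi$ is equivariant. So $H$ preserves $\cM_{\lambda,\mu}$ and $\cA$, and it acts on $\cX_0$. The gradings by $(\lambda,\mu)$ and by degree give further actions of $T\times T$ and of $\C^*$.

Let $\cO=\C[[s]]$ and $\cK=\C((s))$. By an \emph{arc} we mean a homomorphism of $\C[s]$-algebras $\gamma:\cR\to\cO$. Reducing it modulo $s$ gives a point $\gamma(0)\in\cX_0$.

\begin{lem}\label{arcs}
Suppose that $\cR$ is finitely generated, and let $x$ be a smooth point of $\cX_0$. Then the $H\times T\times T$-orbit of $x$ contains the point $\gamma(0)$ of an arc of the form
\[
\gamma(\varphi)=\varphi(s^{\ell_1},\dot w s^{\ell_2})\qquad(\varphi\in\cS),
\]
where $\ell_1,\ell_2$ are cocharacters of $T$ and $\dot w$ represents an element $w\in W$.
\end{lem}
\begin{proof}
The map $s:\cX\to\mathbb A^1$ is flat and its fibre is smooth at $x$. Hence it is smooth at $x$, and the completed local ring is a power series ring $\C[[s,\xi_1,\dots,\xi_k]]$. We substitute elements of $s\cO$ for the $\xi_i$ in such a way that the nonzero series $\pi$ stays nonzero. This gives an arc $\gamma$ with $\gamma(0)=x$ and $\gamma(\pi)\ne0$. Such an arc is the evaluation at a pair $(g_1,g_2)\in G(\cK)^2$.

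The $(\lambda,\mu)$-component of $\cR$ spans the dual of the $\cO$-lattice
\[
\cV_{\lambda,\mu}=\sum_d s^d\cO\cdot V^{\le d},\qquad\text{and}\qquad \cV_{\lambda,\mu}/s\cV_{\lambda,\mu}=V(\lambda)\ast V(\mu).
\]
So a pair $(g_1,g_2)$ defines an arc if and only if $g_1v_\lambda\otimes g_2v_\mu\in\cV_{\lambda,\mu}$ for all $\lambda,\mu$. The point $\gamma(0)$ is then given by the classes of these vectors modulo $s$.

Consider the group
\[
\cG=\{(k_1,k_2)\in G(\cO)^2\mid k_1(0)=k_2(0)\}.
\]
Its elements are the products $(\exp(sy),1)(k,k)$ with $y\in\lie g\otimes\cO$ and $k\in G(\cO)$. Such an element preserves $\cV_{\lambda,\mu}$ and acts on $V(\lambda)\ast V(\mu)$ as $\exp(y(0)\otimes t)\,k(0)\in H$. Therefore $\cG$ acts on these arcs, and it moves $\gamma(0)$ within its $H$-orbit.

By the Iwasawa decomposition, $g_i\in k_is^{\ell_i}U(\cK)$ with $k_i\in G(\cO)$. By the Bruhat decomposition, $k_1(0)^{-1}k_2(0)=b_1\dot wb_2$ with $b_i\in B$. The pair $(k_1b_1,\,k_2b_2^{-1}\dot w^{-1})$ lies in $\cG$, and its inverse moves $\gamma$ to $(b_1^{-1}s^{\ell_1},\dot wb_2s^{\ell_2})$. Modulo $U(\cK)^2$ this differs from $(s^{\ell_1},\dot ws^{\ell_2})$ by the right action of an element of $T\times T$.
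\end{proof}

\section{Normality and the defining relations}\label{normal}
The following proposition explains why the relations \eqref{rel3} suffice. A pole along a divisor in $\cX_0\setminus\cY$ can always be detected in the direction of a single root vector.

\begin{prop}\label{prop-normal}
If $\cR$ is finitely generated and $\cA$ is normal, then $F_{\lambda,\mu}\cong V(\lambda)\ast V(\mu)$ for all $\lambda,\mu\in P^+$.
\end{prop}
\begin{proof}
Suppose that $\cM=\cM_{\lambda,\mu}$ is not contained in $\cA$. The elements of $\cM$ are regular on the open subset $\cY$ of the normal affine variety $\cX_0$. So one of them has a pole along a prime divisor $D\subset\cX_0\setminus\cY$. Let $m>0$ be the largest order of a pole along $D$ of an element of $\cM$.

\smallskip
\emph{Step 1: a fixed point.} Let $D^\circ$ be the set of points $x\in D$ with the following properties:
\begin{itemize}
\item $\cX_0$ and $D$ are smooth at $x$;
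\item $x$ lies on no other component of $\cX_0\setminus\cY$;
\item for a local equation $\xi$ of $D$, the function $\xi^mp$ is nonzero at $x$ for some $p\in\cM$.
\end{itemize}
This is a nonempty open subset of $D$. It is stable under the connected groups $H$ and $T\times T$, because they preserve $\cY$ and $\cM$. By Lemma~\ref{arcs} it contains a point $x=\gamma(0)$ with $\gamma=(s^{\ell_1},\dot ws^{\ell_2})$.

We let the torus $\Sigma=T\times\C^*$ act on $\cY$ by
\begin{equation}\label{action}
(a,z)\cdot[g,y,a_1,a_2]=[\,ag,\ z^{-1}y,\ a^{-1}z^{\ell_1}a_1,\ w^{-1}(a)^{-1}z^{\ell_2}a_2\,].
\end{equation}
This action extends to $\cX_0$. The algebra $\cA$ is spanned by the classes of elements $\varphi s^{-d}$, where $\varphi\in\cS_{\lambda',\mu'}$ satisfies $\varphi(ag_1,ag_2)=\chi(a)\varphi(g_1,g_2)$ for some character $\chi$ of $T$. Under \eqref{action} such a function is multiplied by
\[
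(\chi-\lambda'-w\mu')(a)\,z^{\lambda'(\ell_1)+\mu'(\ell_2)-d}.
\]
Its value at $x$ is the constant term of $s^{\lambda'(\ell_1)+\mu'(\ell_2)-d}\varphi(1,\dot w)$. This vanishes unless $d=\lambda'(\ell_1)+\mu'(\ell_2)$ and $\chi=\lambda'+w\mu'$. Hence $x$ is fixed by $\Sigma$.

\smallskip
\emph{Step 2: an invariant curve.} By complete reducibility there are $\Sigma$-eigenfunctions $\xi_1,\dots,\xi_k\in\cA$ which vanish at $x$ and form local coordinates there, with $\xi_1$ in the ideal of $D$. Let $C$ be the component through $x$ of $\{\xi_2=\dots=\xi_k=0\}$. It is a $\Sigma$-stable curve transversal to $D$, so $C\cap\cY$ is dense in $C$.

Choose a homogeneous $p\in\cM$, of degree $d$, such that $\xi_1^mp$ is nonzero at $x$. Then $p|_C$ has a pole at $x$. We have $d\geq1$, since $\cM$ and $\cA_{\lambda,\mu}$ agree in degree $0$. Choose a point $q=[g,y,a_1,a_2]\in C\cap\cY$ with $p(q)\ne0$. Then $y\neq0$ in $\lie g/\lie b$.

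Let $\bar q=[g,y]$ be the image of $q$ in the tangent bundle of $X$. Its $\C^*$-orbit has dimension one, and its $\Sigma$-orbit has dimension at most one. So $T$ fixes the point $gB$ and preserves the line spanned by $\bar q$. We may therefore assume that
\[
g=\dot u\quad\text{and}\quad y\in\C^*f_\alpha\qquad\text{for some } u\in W,\ \alpha\in R^+ .
\]
Moreover $C$ is the closure of $\C^*q$.

\smallskip
\emph{Step 3: the cocharacters.} The stabilizer of $\bar q$ in $\Sigma$ is the connected group
\[
\{(u(b),\alpha(b)^{-1})\mid b\in T\}.
\]
The orbits of $q$ and of $\bar q$ have the same dimension, so this group fixes $q$ as well. By \eqref{action} this means
\[
b\,u(b)^{-1}\alpha(b)^{-\ell_1}=1,\qquad b\,(w^{-1}u)(b)^{-1}\alpha(b)^{-\ell_2}=1\qquad(b\in T).
\]
After differentiation we get
\[
h-u(h)=\alpha(h)\ell_1,\qquad h-w^{-1}u(h)=\alpha(h)\ell_2\qquad(h\in\lie h).
\]
Thus $u$ and $w^{-1}u$ fix the hyperplane $\ker\alpha$ pointwise, so each of them is $1$ or $s_\alpha$. Accordingly $\ell_1,\ell_2\in\{0,h_\alpha\}$.

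If $\ell_1=\ell_2=0$, then $u=w=1$. In that case $\pi(x)\neq0$, and $x\in\cY$ by Lemma~\ref{levi}, which is false. So at least one of $\ell_1,\ell_2$ equals $h_\alpha$.

\smallskip
\emph{Step 4: the contradiction.} The point $x$ is the limit of $z\cdot q$ for $z\to0$ or for $z\to\infty$. Some $G$-translate $\pi'$ of $\pi$ is nonzero at $q$, and $\pi'(z\cdot q)=z^{\rho(\ell_1+\ell_2)}\pi'(q)$ has a positive exponent. Hence the limit is taken for $z\to0$. Since
\[
p(z\cdot q)=z^{\lambda(\ell_1)+\mu(\ell_2)-d}\,p(q)
\]
has a pole at $z=0$, we conclude that
\[
d>\lambda(\ell_1)+\mu(\ell_2)\geq\min\{\lambda(h_\alpha),\mu(h_\alpha)\}.
\]
Write $p=p_\psi$. Then $p(q)$ is a multiple of $\psi(\dot u\,(f_\alpha\otimes t)^d.\one)$, which is zero by \eqref{rel3}. This contradicts the choice of $q$.
\end{proof}

\section{A criterion for normality}\label{criterion}

\subsection{}
Suppose that $\cR$ is finitely generated. We first describe the canonical class of $\cX$. Let $\omega$ be the $G\times G$-invariant volume form on $G/U\times G/U$. On the open set $(U^-\times T)^2$ it is given by
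\begin{equation}\label{volume}
\omega=\rho(a_1a_2)^2\;du_1\wedge du_2\wedge d\log a_1\wedge d\log a_2 .
\end{equation}
The form $\omega_{\cX}=s^{-N}\omega\wedge ds$ has neither zeros nor poles on $(G/U)^2\times\C^*$. The same holds on the chart \eqref{chart} for $J=\emptyset$.

The complement of $(G/U)^2$ in $\Spec\cS$ has codimension at least two, and the chart meets the irreducible divisor $\cX_0$. Hence $\omega_\cX$ trivializes the canonical sheaf of the normal variety $\cX$.

\begin{defn}
We call $G$ (or $\lie g$) \emph{good} if $\cR$ is finitely generated and the pair $(\cX,\cX_0)$ is plt.
\end{defn}

The trivial group is good, as $\cR=\C[s]$ in that case.

\begin{lem}\label{good}
If $G$ is good, then both assertions of Theorem~\ref{main} hold for $\lie g$, and every $G_J$ is good.
\end{lem}
\begin{proof}
By (S3), $\cX_0$ is normal with rational singularities and $\cX$ is Cohen--Macaulay. As $\cX$ has trivial canonical sheaf, it is Gorenstein, and so is its Cartier divisor $\cX_0$. This is (2), and (1) follows from Proposition~\ref{prop-normal}.

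By Lemma~\ref{levi}, $\cR^{G_J}$ is a quotient of the finitely generated algebra $\cR^G[\pi_J^{-1}]$. The product of $(\cX^{G_J},\cX_0^{G_J})$ with the smooth variety $Y_J$ is an open subset of $(\cX^G,\cX_0^G)$. Hence $G_J$ is good.
\end{proof}

\subsection{}
The criterion asks for one section with the following properties.

\begin{defn}\label{adm}
A section $\varphi\in\cS_{\lambda,\mu}$ is \emph{admissible at $j\in I$} if there is an integer $k\geq1$ such that:
\begin{enumerate}
\item[(a)] $2k\rho-\lambda$ and $2k\rho-\mu$ are dominant, and $(2k\rho-\mu)(h_j)>0$;
\item[(b)] $\ord\varphi\geq kN$;
\item[(c)] the part of degree $kN$ of the polynomial $y\mapsto\varphi(\exp y,1)$ on $\lie n^-$ has the initial monomial $(y_1\cdots y_N)^k$, for some linear coordinates $y_1,\dots,y_N$ and some monomial order.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop-crit}
If there is a section which is admissible at $j$, and if $G_{I\setminus\{j\}}$ is good, then $G$ is good.
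\end{prop}
\begin{proof}
Let $\varphi\in\cS_{\lambda,\mu}$ and $k$ be as in Definition~\ref{adm}.

\smallskip
\emph{Step 1: an lc pair on $Z$.} Let $\lie a\subset\cO_Z$ be the base ideal of the $G$-submodule of $\cS_{\lambda,\mu}$ generated by $\varphi$. By (b), (c) and (S1), the restriction of $\varphi$ to $X\times\{eB\}$ has log canonical threshold at least $1/k$ at $eB$. By (S1) again, $\lie a$ has threshold at least $1/k$ at $(eB,eB)$.

The set of points where $\lie a$ has threshold less than $1/k$ is closed and $G$-stable. It does not contain the diagonal, which is the only closed $G$-orbit in $Z$. So this set is empty.

Let $\varphi'$ be a general element of the $G$-submodule generated by $\varphi$. Let $\varphi''$ be a general element of $\cS_{2k\rho-\lambda,2k\rho-\mu}$, a linear system without base points by (a). We put
\[
\sigma=\varphi'\varphi''\in\cS_{2k\rho,2k\rho},\qquad\Theta=\tfrac1k\dv\sigma .
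\]
Bertini's theorem, applied on a log resolution of $\lie a$, shows that $(Z,\Theta)$ is lc. We have $K_Z+\Theta\sim_\Q0$. The multiplicity of $\Theta$ along the diagonal is at least $N$ by (b). It equals $N$, because the pair is lc and the diagonal has codimension $N$.

\smallskip
\emph{Step 2: finite generation.} If $N=1$, the preimage of the diagonal is the hypersurface defined by a $2\times2$ determinant $\delta$, and $\cR=\cS[s,\delta/s]$.

Let $N\geq2$, and let $\beta:\widetilde Z\to Z$ be the blow-up of the diagonal, with exceptional divisor $E$. Then $\cR$ is the Cox ring of $\widetilde Z$. Denote by $\widetilde\Theta$ the strict transform of $\Theta$. For $0<\epsilon<1/N$ the pair $(Z,(1-\epsilon)\Theta)$ is klt. The effective divisor $\Theta_\epsilon=(1-\epsilon)\widetilde\Theta+(1-\epsilon N)E$ satisfies
\[
K_{\widetilde Z}+\Theta_\epsilon=\beta^*(K_Z+(1-\epsilon)\Theta)\sim_\Q\epsilon\,\beta^*K_Z .
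\]
Hence $(\widetilde Z,\Theta_\epsilon+\epsilon'E)$ is klt for small $\epsilon'>0$. The negative of its log canonical class is $-\epsilon\beta^*K_Z-\epsilon'E$, which is ample. So $\cR$ is finitely generated by (S2).

\smallskip
\emph{Step 3: an lc pair on $\cX$.} Let $\widetilde\sigma=(\varphi's^{-kN})\,\varphi''$. Both factors lie in $\cR$. We consider the rational $k$-canonical form
\[
\Omega=\frac{(\omega\wedge d\log s)^{\otimes k}}{\sigma}=\frac{\omega_\cX^{\otimes k}}{s^k\,\widetilde\sigma}.
\]
On $\cX$ its divisor is $-k(\cX_0+\frac1k\dv\widetilde\sigma)$. On the other hand, \eqref{volume} shows that
\[
\Omega=\frac{(du_1\wedge du_2\wedge d\log a_1\wedge d\log a_2\wedge d\log s)^{\otimes k}}{\sigma(u_1,u_2)}.
\]
The variables $a_1,a_2,s$ parametrize a torus, which we compactify to a product $\mathbb P$ of projective lines with toric boundary $\partial\mathbb P$. The complete variety $Z\times\mathbb P$ is birational to $\cX$. On it the divisor of $\Omega$ is $-k(\Theta\times\mathbb P+Z\times\partial\mathbb P)$.

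This pair is lc by Step 1. Hence $1+\frac1k\ord_\Gamma\Omega\geq0$ for every divisorial valuation $\Gamma$ of the function field. Therefore $(\cX,\cX_0+\frac1k\dv\widetilde\sigma)$ is lc.

\smallskip
\emph{Step 4: the pair $(\cX,\cX_0)$ is plt.} Suppose that $\Gamma$ is an exceptional divisor over $\cX$ of log discrepancy $\le0$ for $(\cX,\cX_0)$. By Step 3 we have $\ord_\Gamma\widetilde\sigma=0$, and hence $\ord_\Gamma\varphi''=0$.

By (a) and the surjectivity of the Cartan product, $\varphi''$ lies in the ideal generated by $\cS_{0,\omega_j}$. So $\cS_{0,\omega_j}$ does not vanish identically on the centre of $\Gamma$. The exchange of the two factors of $G/U\times G/U$ is an automorphism of the pair $(\cX,\cX_0)$. Hence the same is true for $\cS_{\omega_j,0}$.

Choose a point of the centre at which neither of these two spaces vanishes. They are spanned by the $G$-translates of $\pi_j(g_2)$ and of $\pi_j(g_1)$, respectively. So a general $G$-translate of the point lies in the open set $\{\pi_{I\setminus\{j\}}\neq0\}$. By Lemma~\ref{levi} and the assumption on $G_{I\setminus\{j\}}$, the pair is plt on this open set. This is a contradiction.
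\end{proof}

\section{Minors}\label{minors}
It remains to construct admissible sections. They are products of sections of the two kinds described in the next lemma.

\begin{lem}\label{sections}
Let $\be_1,\dots,\be_b$ be linearly independent vectors in a $G$-module. Assume that $B$ preserves $\langle\be_1,\dots,\be_i\rangle$ for all $i\le b$, and let $\varpi_i$ be the weight of $\be_1\wedge\dots\wedge\be_i$.
\begin{enumerate}
\item Let $a\le b$, and let $\eta_1,\dots,\eta_a$ be linear forms vanishing on $\be_1,\dots,\be_b$. There is a section $\varphi\in\cS_{\varpi_a,\varpi_b}$ with $\ord\varphi\geq a$ such that the part of degree $a$ of $\varphi(\exp y,1)$ is $\det(\eta_i(y\be_j))_{1\le i,j\le a}$.
\item Suppose that the module has an invariant symmetric bilinear form for which $\be_1$ is isotropic. Then $Q(g_1,g_2)=(g_1\be_1,g_2\be_1)$ lies in $\cS_{\varpi_1,\varpi_1}$ and has order at least $2$. The quadratic part of $Q(\exp y,1)$ is $-\frac12(y\be_1,y\be_1)$.
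\end{enumerate}
\end{lem}
\begin{proof}
(1) Consider $g_1(\be_1\wedge\dots\wedge\be_a)\wedge g_2(\be_1\wedge\dots\wedge\be_b)$. For $(g_1,g_2)=(g\exp(sy),g)$ it equals
\[
s^a\,g(y\be_1\wedge\dots\wedge y\be_a\wedge\be_1\wedge\dots\wedge\be_b)+O(s^{a+1}).
\]
We pair it with $\eta_1\wedge\dots\wedge\eta_a\wedge\be_1^*\wedge\dots\wedge\be_b^*$, where the $\be_i^*$ are dual to the $\be_i$.

(2) We have $(y\be_1,\be_1)=0$ and $(y^2\be_1,\be_1)=-(y\be_1,y\be_1)$.
\end{proof}

Below, $y_{ij}$ denotes the coefficient of $\be_i$ in $y\be_j$, for $y\in\lie n^-$.

\subsection{}
We begin with $\lie g=\lie{so}_m$ for $m\geq3$, and treat both parities together. Choose a basis $\be_0,\be_1,\dots,\be_{m-1}$ of $\C^m$ with
\[
(\be_0,\be_0)=1,\qquad(\be_0,\be_i)=0,\qquad(\be_i,\be_j)=\delta_{i+j,m}\qquad(i,j\geq1).
\]
Put $\kappa=\lfloor(m-1)/2\rfloor$ and $\kappa'=\lfloor(m-2)/2\rfloor$. The stabilizer of the isotropic flag spanned by $\be_1,\dots,\be_\kappa$ is a Borel subgroup. We have $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$ and
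\begin{equation}\label{rho}
2\rho=\sum_{k\le\kappa'}\varpi_k+\sum_{k\le\kappa}\varpi_k,\qquad N=\sum_{k\le\kappa'}k+\sum_{k\le\kappa}k .
\end{equation}
For $i,j\geq1$ we have $y_{ij}=-y_{m-j,m-i}$. The entries
\[
y_{ij}\quad(1\le j<i,\ i+j\le m-1),\qquad y_{0j}\quad(1\le j\le\kappa)
\]
are linear coordinates on $\lie n^-$.

We use the following minors of $y$, all on the columns $1,\dots,k$:
\begin{align*}
M_{2k+1}&:\ \text{rows } k+1,\dots,2k, &&1\le k\le\kappa',\\
M_{2k}&:\ \text{rows } 0,\,k+1,\dots,2k-1, &&2\le k\le\kappa .
\end{align*}
Thus $M_c$ is defined for $3\le c\le m-1$. By Lemma~\ref{sections}, a minor $M_c$ of size $k$ is the part of degree $k$ of a section $\varphi_c\in\cS_{\varpi_k,\varpi_k}$ of order at least $k$.

\begin{lem}\label{so}
The section $\varphi=Q\cdot\prod_{c=3}^{m-1}\varphi_c^2$ is admissible at the node $1$.
\end{lem}
\begin{proof}
We verify Definition~\ref{adm} with the integer $2$. By \eqref{rho}, both weights of $\varphi$ are equal to $4\rho-\varpi_1$, and $\ord\varphi\geq2N$. This gives (a) and (b).

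Order the variables by
\begin{equation}\label{lex}
y_{ij}>y_{i'j'}\quad\text{if } j<j',\quad\text{or if } j=j'\text{ and } i>i'.
\end{equation}
We compare monomials first by their total degree in $y_{01},\dots,y_{0\kappa}$, and then lexicographically. The quadratic part of $Q$ is a nonzero multiple of $y_{01}^2+\sum_{i=2}^{m-2}y_{i1}y_{m-i,1}$. Its initial monomial is $y_{01}^2$.

Each $M_c$ is homogeneous in the variables $y_{0j}$, so only the lexicographic order matters for it. Let $1\le j<c/2$. Consider the submatrix of the matrix of $M_c$ formed by the columns $\geq j$ and the rows $\le c-j$. An entry of this submatrix in row $i\geq1$ which is not a coordinate is either zero, or the negative of a coordinate from the column
\[
m-i\geq m-c+j>j.
\]
So the largest variable in the submatrix is the corner entry $y_{c-j,j}$, and it occurs only there. Expanding successively along the columns, we find the initial monomials
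\[
\prod_{j\le k}y_{2k+1-j,j}\ \text{ for } M_{2k+1},\qquad y_{0k}\prod_{j<k}y_{2k-j,j}\ \text{ for } M_{2k}.
\]
Together these contain every coordinate except $y_{01}$ exactly once. This proves (c).
\end{proof}

\subsection{}
Next let $\lie g=\lie{sp}_{2n}$. We use a basis $\be_1,\dots,\be_{2n}$ in which the symplectic form is antidiagonal. Then $\varpi_k=\omega_k$ for $k\le n$, and $y_{ij}=\pm y_{2n+1-j,2n+1-i}$. The entries $y_{ij}$ with $j<i$ and $i+j\le2n+1$ are linear coordinates on $\lie n^-$.

We use the following minors on the columns $1,\dots,k$:
\begin{align*}
M_{2k+1}&:\ \text{rows } k+1,\dots,2k, &&1\le k\le n,\\
M_{2k+2}&:\ \text{rows } k+2,\dots,2k+1, &&1\le k\le n-1.
\end{align*}
By Lemma~\ref{sections} they come from sections $\varphi_{2k+1}\in\cS_{\omega_k,\omega_k}$ and $\varphi_{2k+2}\in\cS_{\omega_k,\omega_{k+1}}$ of order at least $k$.

\begin{lem}\label{sp}
The section $\varphi=\prod_{c=3}^{2n+1}\varphi_c$ is admissible at the node $1$.
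\end{lem}
\begin{proof}
We verify Definition~\ref{adm} with the integer $1$. The weights of $\varphi$ are $2\rho-\omega_n$ and $2\rho-\omega_1$, and $\ord\varphi\geq n^2=N$.

We use the lexicographic order defined by \eqref{lex}. Consider again the submatrix of the matrix of $M_c$ with columns $\geq j$ and rows $\le c-j$. An entry $y_{ij'}$ of it which is not a coordinate equals $\pm y_{2n+1-j',2n+1-i}$, and $2n+1-i\geq j$. Equality holds only if $c=2n+1$ and $i=c-j$. In that case $j'>j$, so $2n+1-j'<c-j$.

Thus the corner entry $y_{c-j,j}$ is the largest variable in the submatrix, and it occurs only there. The initial monomial of $M_c$ is therefore the product of all coordinates $y_{ij}$ with $i+j=c$. This gives (c).
\end{proof}

\subsection{}
Finally let $\lie g$ be of type $G_2$, with $\alpha_1$ short. The $7$-dimensional module is orthogonal. It has a basis $\be_1,\dots,\be_7$ of weights
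\[
2\alpha_1+\alpha_2,\quad\alpha_1+\alpha_2,\quad\alpha_1,\quad0,\quad-\alpha_1,\quad-\alpha_1-\alpha_2,\quad-2\alpha_1-\alpha_2 .
\]
So $\varpi_1=\omega_1$ and $\varpi_2=\omega_2$. Write $y=\sum x_{pq}f_{p\alpha_1+q\alpha_2}$. All weight spaces have dimension one. Hence $f_\alpha$ is nonzero between any two weight spaces whose weights differ by $\alpha$. Up to a nonzero constant in each entry we obtain
\[
(y_{21},y_{31},y_{41},y_{51},y_{61})=(x_{10},x_{11},x_{21},x_{31},x_{32}),\qquad(y_{32},y_{42},y_{52})=(x_{01},x_{11},x_{21}).
\]
Let $\varphi_{34},\varphi_{45}\in\cS_{\omega_2,\omega_2}$ be the sections attached by Lemma~\ref{sections} to the rows $\{3,4\}$ and $\{4,5\}$.

\begin{lem}\label{g2}
The section $\varphi=Q\,\varphi_{34}\,\varphi_{45}$ is admissible at the node $1$.
\end{lem}
\begin{proof}
Both weights of $\varphi$ are $\omega_1+2\omega_2=2\rho-\omega_1$, and $\ord\varphi\geq6=N$. The quadratic parts of the three factors contain exactly the monomials
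\[
\{x_{10}x_{32},\ x_{11}x_{31},\ x_{21}^2\},\qquad\{x_{01}x_{21},\ x_{11}^2\},\qquad\{x_{31}x_{11},\ x_{21}^2\}.
\]
Take a lexicographic order whose three largest variables are $x_{10}>x_{01}>x_{31}$. Then the first monomial in each set is the initial one. Their product contains each of the six variables once.
\end{proof}

\subsection{}
We put the pieces together.
\begin{proof}[Proof of Theorem~\ref{main}]
Removing the node $1$ turns $\lie{so}_m$ into $\lie{so}_{m-2}$ for $m\geq5$. It turns $\lie{so}_4$ into $\lie{so}_3$, and $\lie{so}_3$ into the zero algebra. By Lemma~\ref{so}, Proposition~\ref{prop-crit} and induction, $\lie{so}_m$ is good for all $m\geq3$.

In the same way, Lemma~\ref{sp} shows that $\lie{sp}_{2n}$ is good for all $n$. Lemma~\ref{g2} shows that $G_2$ is good, since $\lie{sl}_2$ is. Finally, $\lie{sl}_n$ is the derived algebra of a Levi subalgebra of $\lie{sp}_{2n}$, so it is good by Lemma~\ref{good}. The same lemma now gives the theorem.
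\end{proof}

\begin{rem}\label{rem-exc}
Propositions~\ref{prop-normal} and~\ref{prop-crit} hold in every type. In types $E_6,E_7,E_8$ and $F_4$ we have not found an admissible section, and we do not know whether one exists.
\end{rem}

\section{Partial order, Weyl modules and the PBW filtration}\label{poset}
Throughout this section, $\lie g$ is of classical type or of type $G_2$.

\subsection{}
Let $\lambda+\mu=\lambda'+\mu'$. As in \cite{CFS} we write $(\lambda,\mu)\preceq(\lambda',\mu')$ if
\[
\min\{\lambda(h_\alpha),\mu(h_\alpha)\}\le\min\{\lambda'(h_\alpha),\mu'(h_\alpha)\}\quad\text{for all }\alpha\in R^+ .
\]
The first two corollaries are the applications of the conjecture that were foreseen in \cite{Fou}.

\begin{coro}\label{cor-cfs}
If $(\lambda,\mu)\preceq(\lambda',\mu')$, then there is a surjection of graded $\lie g[t]$-modules
\[
V(\lambda')\ast V(\mu')\twoheadrightarrow V(\lambda)\ast V(\mu).
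\]
In particular $c_{\lambda,\mu}^\tau\le c_{\lambda',\mu'}^\tau$ for all $\tau\in P^+$.
\end{coro}
\begin{proof}
The defining relations of $F_{\lambda',\mu'}$ hold in $F_{\lambda,\mu}$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{rem}
For three factors, the fusion product has no presentation which depends only on the multisets $\{\lambda_1(h_\alpha),\lambda_2(h_\alpha),\lambda_3(h_\alpha)\}$, $\alpha\in R^+$. Indeed, for $\lie{sl}_3$ the triple $(\omega_1,2\omega_2,2\omega_1+\omega_2)$ and the triple of dual weights give the same multisets. The tensor product for the first triple is
\[
\big(V(\omega_1+2\omega_2)\otimes V(2\omega_1+\omega_2)\big)\oplus V(2\rho)\oplus V(\rho)\oplus V(3\omega_1),
\]
and this module is not self-dual.
\end{rem}

\subsection{}
For $\nu\in P^+$ let $W_2(\nu)$ be the graded local Weyl module of $\lie g\otimes\C[t]/(t^2)$. It is defined by the relations \eqref{rel1} and \eqref{rel2}, with $\nu$ in place of $\lambda+\mu$.

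\begin{coro}\label{cor-weyl}
If $|(\lambda-\mu)(h_\alpha)|\le1$ for all $\alpha\in R^+$, then $W_2(\lambda+\mu)\cong V(\lambda)\ast V(\mu)$. In particular $W_2(2\lambda)\cong V(\lambda)\ast V(\lambda)$ for every $\lambda\in P^+$.
\end{coro}
\begin{proof}
Put $\nu=\lambda+\mu$. In the integrable module $W_2(\nu)$, the vector $(f_\alpha\otimes t)^k.\one$ is killed by $e_\alpha$ and has $h_\alpha$-weight $\nu(h_\alpha)-2k$. So it is zero for
\[
k>\lfloor\nu(h_\alpha)/2\rfloor=\min\{\lambda(h_\alpha),\mu(h_\alpha)\}.
\]
Hence $W_2(\nu)=F_{\lambda,\mu}$, and Theorem~\ref{main} applies.
\end{proof}
In type $A$, every dominant weight is the sum of such a pair \cite{CFS}, so all the modules $W_2(\nu)$ are covered.

\subsection{}
Let $V(\mu)^a$ be the graded module associated with the PBW filtration of $V(\mu)=U(\lie n^-)v_\mu$. It is a cyclic $S(\lie n^-)$-module. We identify $\lie n^-$ with $\lie g/\lie b$, and denote by $\circ$ the resulting action of $\lie b$ on $S(\lie n^-)$. Let $\mathcal I(\mu)\subset S(\lie n^-)$ be the ideal generated by the spaces $U(\lie n^+)\circ f_\alpha^{\mu(h_\alpha)+1}$, $\alpha\in R^+$.

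\begin{coro}\label{cor-pbw}
For every $\mu\in P^+$ we have $V(\mu)^a\cong S(\lie n^-)/\mathcal I(\mu)$.
\end{coro}
\begin{proof}
The quotient $M=S(\lie n^-)/\mathcal I(\mu)$ is a finite-dimensional $B$-module. It maps onto $V(\mu)^a$, because $\lie n^+$ preserves the PBW filtration and kills $v_\mu$. So it is enough to show that $\dim M\le\dim V(\mu)$.

Choose $\lambda$ so large that $\lambda-\mu$ is dominant and all weights of $M'=M\otimes\C_{\lambda+\mu}$ are dominant. We let $\lie g\otimes t$ act on $M'$ by multiplication through $\lie g/\lie b$. Then $\widetilde M=U(\lie g)\otimes_{U(\lie b)}M'$ is a module over $\lie g\otimes\C[t]/(t^2)$, generated by $1\otimes1$.

Let $\overline M$ be the largest finite-dimensional quotient of $\widetilde M$ as a $\lie g$-module. Its dual is $H^0(X,G\times^B(M')^*)$. By the Borel--Weil--Bott theorem, $\overline M$ has exactly $\dim M$ simple summands.

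The action of $\lie g\otimes t$ defines a map of $\lie g$-modules $\widetilde M\to\lie g^*\otimes\overline M$, and this map factors through $\overline M$. So $\overline M$ is a $\lie g[t]$-module. Its generator satisfies \eqref{rel1}--\eqref{rel3}, hence $\overline M$ is a quotient of $F_{\lambda,\mu}$. By Theorem~\ref{main}, $\dim M$ is at most the number of simple summands of $V(\lambda)\otimes V(\mu)$. This number is at most $\dim V(\mu)$.
\end{proof}

\end{document}
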